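\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\newcommand{\ro}{\overrightarrow{r_1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\st}{{*}}

\begin{document}
\title{Oriented Ramsey numbers of bounded-degree digraphs are polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For an acyclic digraph $H$, let $\ro(H)$ be the smallest $N$ for which no $N$-vertex tournament is $H$-free. Fox, He, and Wigderson constructed $n$-vertex acyclic digraphs of maximum degree $\Delta$ with $\ro(H)\ge n^{\Omega(\Delta^{2/3}/\log^{5/3}\Delta)}$, and conjectured that super-polynomial growth occurs for some fixed $\Delta$. We improve their lower bound to $n^{\Omega(\Delta)}$, and we disprove their conjecture by showing that every such digraph satisfies
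\[
\ro(H)\le n^{O_\Delta(1)}.
\]
The upper bound follows from a new case of the Erd\H os--Hajnal conjecture: it holds for every tournament that has a vertex ordering whose backward edges form a partial order.
\end{abstract}

\section{Introduction}

By a theorem of Chv\'atal, R\"odl, Szemer\'edi, and Trotter \cite{CRST}, graphs of bounded degree have Ramsey numbers linear in their order. This paper concerns the corresponding question for tournaments. The \emph{oriented Ramsey number} $\ro(H)$ of an acyclic digraph $H$ is the smallest $N$ for which no $N$-vertex tournament is $H$-free. It is exponential in $|V(H)|$ for transitive tournaments \cite{EM,St} and linear for oriented trees (see \cite{KMO}). Buci\'c, Letzter, and Sudakov \cite{BLS} asked whether it is linear whenever $H$ has bounded degree.

Let $f_\Delta(n)$ be the maximum of $\ro(H)$ over acyclic digraphs with $n$ vertices and maximum degree at most $\Delta$. Fox, He, and Wigderson \cite{FHW} gave a negative answer by proving that, for $n$ large in terms of $\Delta$,
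\begin{equation}\label{eq:old}
n^{\Omega(\Delta^{2/3}/\log^{5/3}\Delta)}\le f_\Delta(n)\le n^{O(\Delta\log n)}.
\end{equation}
They also showed that the analogous function for $2$-edge-colored tournaments is super-polynomial, and they expected the same with one color.

\begin{conj}[{\cite[Conjecture 6.1]{FHW}}]\label{conj}
For some fixed $\Delta$, we have $f_\Delta(n)\ge n^{\omega(1)}$.
\end{conj}

Since then, linear bounds have been proved for bounded-degree graded digraphs by Morawski and Wigderson \cite{MW}, and more generally under bounded graded bandwidth by Brada\v c, Morawski, Sudakov, and Wigderson \cite{BMSW2}. The latter authors \cite{BMSW1} found sparse digraphs of unbounded degree with super-polynomial oriented Ramsey number, and Li \cite{Li} strengthened the multicolor lower bound. To our knowledge, neither side of \eqref{eq:old} has been improved.

We improve both sides. Our main result shows that Conjecture~\ref{conj} is false.

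\begin{thm}\label{thm:upper}
For every $\Delta\ge1$ there is a constant $C$ such that every acyclic digraph $H$ with $n$ vertices and maximum degree at most $\Delta$ satisfies $\ro(H)\le n^{C}$.
\end{thm}

Thus $\log f_\Delta(n)=\Theta_\Delta(\log n)$, which solves the one-color case of \cite[Problem 6.2]{FHW}. Our second result shows that the exponent grows at least linearly with $\Delta$.

\begin{thm}\label{thm:lower}
There is an absolute constant $c>0$ such that $f_\Delta(n)\ge n^{c\Delta}$ for all $\Delta\ge1$ and all $n$ sufficiently large in terms of $\Delta$.
\end{thm}

Both theorems come from a connection with the Erd\H os--Hajnal conjecture \cite{EH}. Let $\alpha(T)$ be the largest order of a transitive subtournament of $T$. In the equivalent form found by Alon, Pach, and Solymosi \cite{APS}, the conjecture says that for every tournament $Q$ there is a $g$ such that $\alpha(T)\ge|T|^{1/g}$ for all $Q$-free tournaments $T$. Nguyen, Scott, and Seymour \cite{NSS} proved this when $V(Q)$ is a union of two transitive sets, through their theorem on graphs of bounded VC-dimension. We need a larger class of tournaments $Q$.

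An \emph{ordered poset} $P$ is a finite set with a partial order $<_P$ and a linear order $<$ extending it. We usually identify the linearly ordered set with $[|P|]$. Define the tournament $T_P$ on $P$ as follows: for $u<v$, put $v\to u$ if $u<_Pv$, and $u\to v$ otherwise.

\begin{thm}\label{thm:EH}
For every ordered poset $P$ there is a $g$ such that every $T_P$-free tournament $T$ satisfies $\alpha(T)\ge|T|^{1/g}$.
\end{thm}

The tournaments treated in \cite{NSS} arise from posets of height at most two. For general $P$, the $T_P$-free tournaments have unbounded VC-dimension, so the ultra-strong regularity lemma used in \cite{NSS} is unavailable. Most of our work goes into finding a substitute for it.

Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}. Section~\ref{sec:cells} proves the substitute just mentioned, using the Graham--Rothschild theorem and Brouwer's fixed point theorem. Section~\ref{sec:upper} deduces Theorems~\ref{thm:EH} and~\ref{thm:upper}, and Section~\ref{sec:conc} discusses what remains open.

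\paragraph{Notation and terminology.}
The degree of a vertex is the sum of its in-degree and out-degree. A \emph{homomorphism} is a vertex map, not necessarily injective, that sends edges to edges and preserves their directions. Logarithms have base $2$. We use the standard bound $\alpha(T)\ge\log|T|$ from \cite{St}.

\section{Lower bounds}\label{sec:lower}

As in \cite{CFLS,FHW}, our host tournament is a lexicographic power $R^m$. Its vertex set is $V(R)^m$, and two tuples are joined according to the first coordinate in which they differ. Section~\ref{sub:ladders} shows that one bounded-degree acyclic digraph with no homomorphism to $R$, however large, yields small digraphs with no homomorphism to $R^m$. Section~\ref{sub:obs} constructs $R$ and such a digraph.

\subsection{Ladders}\label{sub:ladders}

\begin{lem}\label{lem:ladder}
Let $t,D\ge2$, let $R$ be a tournament with $\alpha(R)\le t$, and let $G$ be an acyclic digraph of maximum degree at most $D$ with no homomorphism to $R$. For every $m\ge0$ there is an acyclic digraph $H_m$ with $O_{G,t}(t^m)$ vertices and maximum degree at most $3D+2$ that has no homomorphism to $R^m$.
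\end{lem}

\begin{proof}
We place vertices on a line, with all edges pointing right. A \emph{rung} is a pair $(a,b)$ with $a$ to the left of $b$. To \emph{attach} a vertex $v$ lying between them is to add the edges $a\to v\to b$. A \emph{ladder} is a nested sequence of rungs, in which both vertices of each rung after the first are attached to the preceding rung.

Call a map $\phi$ into $V(R)$ a \emph{weak homomorphism} if every edge is either preserved or sent to a single vertex, and call a rung $(a,b)$ \emph{closed} if $\phi(a)=\phi(b)$. A vertex attached to a closed rung has the same image as the rung. So if one rung of a ladder is closed, then $\phi$ is constant from that rung onwards.

The digraph $H_m$ will have a \emph{root}, the rung formed by its two outermost vertices. These will have degree at most $3$, and every weak homomorphism that closes the root will be constant. Let $H_0$ be a single edge. To build $H_m$, place copies $G_i$ of $G$ and $H^i$ of $H_{m-1}$ in the order $G_0,H^1,G_1,\dots,H^t,G_t$, and do the following.
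\begin{enumerate}
\item For each edge $e=ab$ of each $G_i$, add a ladder $L_e$ whose first rung is attached to $(a,b)$.
\item For all $i<j$ and all edges $e$ of $G_i$ and $e'$ of $G_j$, add an edge from $L_e$ to $L_{e'}$.
\item For each $i\in[t]$, add a ladder $L_i$ between $G_{i-1}$ and $G_i$ whose last rung is the root of $H^i$. For all edges $e$ of $G_{i-1}$ and $e'$ of $G_i$, choose $a\in L_e$ and $b\in L_{e'}$, and attach both vertices of a non-final rung of $L_i$ to $(a,b)$.
\item Surround everything by one more ladder, whose first rung is the new root. Attach each previously constructed vertex outside $H^1\cup\dots\cup H^t$ to its own rung of this ladder.
\end{enumerate}
Make the ladders long enough that no vertex is chosen twice in steps 2 and 3. Vertices of the $G_i$ then have degree at most $3D+2$, and ladder vertices have degree at most $8$. The root has the required properties. Also $|H_m|\le t|H_{m-1}|+O_{G,t}(1)$.

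There is no homomorphism from $H_0$ to the single vertex $R^0$. Suppose that there is one from $H_m$ to $R^m$, and let $\phi$ be its first coordinate, which is a weak homomorphism. Each $G_i$ has an edge $e_i$ whose ends have the same image $v_i$, and $\phi$ equals $v_i$ on $L_{e_i}$. By step 2, for $i<j$ we have $v_i=v_j$ or $v_i\to v_j$. Since $\alpha(R)\le t$, we have $v_i=v_j$ for some $i<j$, and hence $v_i=v_{i+1}$. By step 3 the root of $H^{i+1}$ is closed, so $\phi$ is constant on $H^{i+1}$. The remaining coordinates give a homomorphism from $H_{m-1}$ to $R^{m-1}$, which is impossible by induction.
\end{proof}

\subsection{A finite obstruction}\label{sub:obs}

Let $d$ be a sufficiently large integer and $r=\lfloor d^{d/100}\rfloor$. We take $R$ to be a randomly perturbed transitive tournament, as in constructions bounding Erd\H os--Hajnal exponents \cite{Ch}. Call an edge $a\to b$ on $[r]$ \emph{backward} if $a>b$.

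\begin{lem}\label{lem:R}
There is a tournament $R$ on $[r]$ with $\alpha(R)\le d^3$ such that, for all $A,B\subseteq[r]$ of size $d^2$, at most $d^{7/2}$ backward edges go from $A$ to $B$.
\end{lem}

\begin{proof}
Make each edge backward independently with probability $1/d$. By the Chernoff bound, a given pair $A,B$ fails with probability at most $2^{-d^{7/2}}$, and there are at most $2^{d^3\log d}$ pairs. A set of $d^3$ vertices contains $d^6/10$ edge-disjoint triangles, each cyclic with probability at least $1/(2d)$. So it is transitive with probability at most $e^{-d^5/20}$, and there are at most $2^{d^4\log d}$ such sets.
\end{proof}

The next construction spreads edges over many scales, so that every map into $[r]$ fails to increase along a constant fraction of them. This idea appears in work of Guruswami, Manokaran, and Raghavendra \cite{GMR}.

\begin{lem}\label{lem:G}
Some acyclic digraph of maximum degree at most $12d$ has no homomorphism to $R$.
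\end{lem}

\begin{proof}
A \emph{gadget} has $d^2$ main vertices, divided into $d$ consecutive groups of size $d$. Each group spans a transitive tournament. For every two groups there is an auxiliary vertex, which receives edges from all of the first group and sends edges to all of the second. A gadget is acyclic with maximum degree $2d$, and any homomorphism from it to $R$ is injective on the main vertices.

Let $\ell=400r$. Take $2^\ell$ consecutive blocks, each consisting of $r$ gadgets, and let $n$ be the total number of main vertices. Define a random pair $(x,y)$ as follows. Choose a length uniformly from $2,4,\dots,2^\ell$, and then a uniform dyadic interval $I$ of blocks of that length. Let $x$ and $y$ be independent uniform main vertices of its left half $I'$ and its right half $I''$. Sample $dn$ such pairs independently. We claim that each of the following holds with probability more than $2/3$.
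\begin{enumerate}
\item For every map $\phi$ from the main vertices to $[r]$, at least $dn/20$ samples satisfy $\phi(x)\ge\phi(y)$.
\item For every such $\phi$ that is injective on each gadget, fewer than $dn/40$ samples are sent to backward edges of $R$.
\item At most $dn/40$ samples share an endpoint with $10d$ or more other samples.
\end{enumerate}

For the first, let $f$ be a map to $[r]$ that is constant on blocks, and let $\mu_I$ be its distribution on $I$. The identity
\[
\tfrac14\|\mu_{I'}-\mu_{I''}\|_2^2=\tfrac12\big(\|\mu_{I'}\|_2^2+\|\mu_{I''}\|_2^2\big)-\|\mu_I\|_2^2
\]
telescopes to give $\E\|\mu_{I'}-\mu_{I''}\|_2^2\le4/\ell$. Hence $\E\|\mu_{I'}-\mu_{I''}\|_1\le1/10$, and $\Pr[f(x)\ge f(y)]\ge2/5$. If $A$ and $B$ each contain at least half the main vertices of every block, then
\[
\Pr[x\in A,\ y\in B,\ f(x)\ge f(y)]\ge1/10.
\]
By Hoeffding's inequality, fewer than $dn/20$ samples lie in this event with probability at most $e^{-dn/200}$. We take a union bound over the at most $8^n$ triples $(f,A,B)$. Given $\phi$, we then let $f$ be a median of $\phi$ on each block, $A=\{\phi\ge f\}$, and $B=\{\phi\le f\}$.

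For the second, Lemma~\ref{lem:R} shows that each sample is sent to a backward edge with probability at most $d^{-1/2}$. So the failure probability is at most $r^n2^{dn}d^{-dn/80}<1/3$. For the third, each main vertex is an endpoint of a sample with probability $2/n$. A given sample therefore meets $10d$ others with probability $e^{-\Omega(d)}$, and Markov's inequality applies.

Fix an outcome with all three properties. Discard the samples counted in the third, and add the rest as edges $x\to y$. The resulting digraph is acyclic, with maximum degree at most $12d$. By the first and third properties, a homomorphism to $R$ would send at least $dn/40$ samples to backward edges. This contradicts the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Since $f_\Delta(n)\ge n$, we may assume that $\Delta$ is large. Let $d=\lfloor(\Delta-2)/36\rfloor$, and apply Lemma~\ref{lem:ladder} with $t=d^3$ and $D=12d$. Take the largest $m$ with $|H_m|\le n$ and add isolated vertices. This gives $f_\Delta(n)>r^m\ge n^{\log r/\log t-o(1)}\ge n^{d/400}$ for large $n$.
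\end{proof}

\section{Large cells}\label{sec:cells}

A \emph{relation} on a finite set $V$ is a function $c:V\times V\to\{0,1\}$. A sequence $(x_v)_{v\in F}$ in $V$, with repetitions allowed, \emph{realizes} the ordered poset $F$ in color $\eps\in\{0,1\}$ if, for all $u<v$,
\[
c(x_u,x_v)=\eps\quad\Longleftrightarrow\quad u<_Fv.
\]
We say that $c$ \emph{avoids} $F$ if no sequence realizes $F$ in either color. For $Z\subseteq V$, two elements $y,y'$ lie in the same \emph{$Z$-cell} if $c(z,y)=c(z,y')$ for all $z\in Z$. A \emph{cell} is a $Z$-cell for some $Z$.

\begin{thm}\label{thm:cell}
For every ordered poset $F$ there is an $s$ with the following property. Let $m\ge2$, and let $c$ be a relation on an $N$-element set that avoids $F$. Then there is a cell $Y$ such that, for every $U\subseteq Y$ with $|U|\le m$, some $U$-cell contains more than $N/m^s$ elements of $Y$.
\end{thm}

Here is the plan. If the theorem fails, we find an element $w$ for which the function $c(\cdot,w)$ is hard to predict. We then run two random processes indexed by posets. Comparable pairs satisfy $c(x,x')=c(x,w)$ in the first process and $c(x,x')\ne c(x,w)$ in the second. A Ramsey argument forces some independent pairs in each process to behave like its comparable pairs. Finally, a fixed point argument gives the two processes matching marginal distributions, and this leads to a contradiction.

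\subsection{Two consequences of avoiding a poset}

Two elements of a poset \emph{touch} if they have a common lower bound, possibly one of the two. They are \emph{remote} if no element touches both. In particular, remote elements do not touch each other.

We use the following case of the Graham--Rothschild theorem \cite{GR}; see \cite{Ma} for a related application to posets. For all $k\le n$ and $r$ there is an $M$ such that, if the families of $k$ disjoint nonempty subsets of $[M]$ are $r$-colored, then there are disjoint nonempty sets $B_1,\dots,B_n\subseteq[M]$ for which all such families consisting of unions of the $B_i$ have the same color. By repeated application, this holds for all $k\le8$ simultaneously, with one color for each $k$.

\begin{lem}\label{lem:ramsey}
For every ordered poset $F$ and every $K\ge2$, there is an ordered poset $P$ with the following property. Suppose that $c$ avoids $F$, and that $(x_v)_{v\in P}$ satisfies $c(x_u,x_v)=\eps$ whenever $u<_Pv$. Then there is a set $I$ of $K$ pairwise remote elements such that $c(x_u,x_v)=\eps$ for all $u<v$ in $I$.
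\end{lem}

\begin{proof}
By enlarging $F$, assume that $q=|F|\ge K$. Let $n=q^2+2q+2$, and let $M$ be large. The elements of $P$ are the words in $\{0,1,\st\}^M$ that contain a $1$. Put $a\le_Pb$ if $b$ is obtained from $a$ by changing some letters to $\st$, and order $P$ lexicographically with $0<1<\st$. If $b$ touches $a$, then $a$ is nonzero wherever $b$ has a $1$. So words with disjoint supports are remote.

For $a<b$, list the distinct pairs $a_ib_i\ne00$ in order of first appearance, and call this list the \emph{type} of $(a,b)$. The pair $(a,b)$ is determined by its type and by the family of at most eight sets on which the listed pairs occur. Color each family by the function sending a type to the corresponding value $c(x_a,x_b)$, and apply the Graham--Rothschild theorem. Sort the resulting sets $B_i$ by their minima. Words that are constant on each $B_i$ and zero elsewhere can now be identified with words of length $n$. Among these words, $c(x_a,x_b)=\chi(\tau)$ depends only on the type $\tau$.

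Consider the types
\begin{align*}
\tau_0&=(0\st,\st0,10,01),&\tau_1&=(0\st,\st0,\st\st,10,01),\\
\tau_2&=(0\st,\st0,\st\st,1\st,\st1),&\tau_3&=(0\st,\st0,\st\st,1\st,\st1,11).
\end{align*}
Given $i\in\{1,2,3\}$ and a graph $Q$ on $[q]$, we construct words $a^1<\dots<a^q$ in which edges have type $\tau_i$ and non-edges have type $\tau_{i-1}$. Start with coordinates $e_q,\dots,e_1$, where $a^v(e_u)$ is $\st$ if $u=v$ and $0$ otherwise. Continue as follows, filling unused coordinates with zeros.
\begin{itemize}
\item For $i=1$, add for each edge a coordinate that is $\st$ at its ends and $0$ elsewhere. Then add $f_1,\dots,f_q$, where $a^v(f_u)$ is $1$ if $u=v$ and $0$ otherwise.
\item For $i=2$, add a coordinate that is $\st$ in every word. Then add $f_1,\dots,f_q$, where $a^v(f_u)$ is $1$ if $u=v$, is $\st$ if $uv$ is an edge, and is $0$ otherwise.
\item For $i=3$, use the previous construction for the complete graph. Then add for each edge of $Q$ a coordinate that is $1$ at its ends and $\st$ elsewhere.
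\end{itemize}
Taking $Q$ to be the comparability graph of $F$ shows that $\chi(\tau_0)=\chi(\tau_1)=\chi(\tau_2)=\chi(\tau_3)$, since otherwise $F$ is realized.

Finally, use the coordinates $e_q,\dots,e_1$, one coordinate that is always $\st$, the coordinates $f_1,\dots,f_q$, and one coordinate that is always $1$. Let $a^v(e_u)$ be $\st$ if $u\le_Fv$ and $0$ otherwise. Let $a^v(f_u)$ be $1$ if $v\le_Fu$ and $\st$ otherwise. Then $u<_Fv$ implies $a^u<_Pa^v$, and every incomparable pair has type $\tau_3$. As $F$ is not realized, $\chi(\tau_3)=\eps$. Hence $\chi(\tau_0)=\eps$, and the first construction with $Q$ empty gives $I$.
\end{proof}

The next lemma is a partite form of a familiar consequence of the regularity lemma. We need its output to vary continuously. Given probability measures $\Lambda_1,\dots,\Lambda_L$ on $V$, let $d_{ij}(A,B)$ be the mean of $c(x,y)$ for independent $x\sim\Lambda_i(\cdot\mid A)$ and $y\sim\Lambda_j(\cdot\mid B)$.

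\begin{lem}\label{lem:reg}
For every ordered poset $F$, $p\ge2$, and $0<\eta<1$, there are $L$ and $\gamma>0$ such that the following holds whenever $c$ avoids $F$. One can assign to each tuple $\Lambda=(\Lambda_1,\dots,\Lambda_L)$ distributions $\rho_1,\dots,\rho_L$ on subsets of $V$, continuously in $\Lambda$, with this property. For each $\Lambda$ there are a $p$-set $J\subseteq[L]$ and $\eps\in\{0,1\}$ such that, with probability at least $\gamma$, independent sets $W_j\sim\rho_j$ satisfy
\begin{equation}\label{eq:pure}
\Lambda_j(W_j)\ge\gamma\quad(j\in J),\qquad |d_{ij}(W_i,W_j)-\eps|\le\eta\quad(i<j\text{ in }J).
\end{equation}
\end{lem}

\begin{proof}
We use Szemer\'edi's regularity lemma for probability spaces (see \cite{Tao}). For each $\zeta>0$ it gives partitions $\mathcal P_1,\dots,\mathcal P_L$ of $V$, each with at most $R=R(\zeta,L)$ parts, such that for all $i<j$ the pairs in $\mathcal P_i\times\mathcal P_j$ that are not $\zeta$-regular have total $\Lambda_i\times\Lambda_j$-measure at most $\zeta$. Here a pair is $\zeta$-regular if passing to subsets of relative measure at least $\zeta$ changes $d_{ij}$ by at most $\zeta$.

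Let $L$ be the three-color Ramsey number of a clique of order $\max(p,|F|)$, and let $\zeta$ be small in terms of $L$ and $\eta$. Choose a part $A_j\in\mathcal P_j$ according to $\Lambda_j$, independently for each $j$. With positive probability all pairs are $\zeta$-regular and all $\Lambda_j(A_j)>\beta:=1/(2LR)$. Color each pair according to whether its density is below $\eta/2$, above $1-\eta/2$, or neither. By the counting lemma, a clique of order $|F|$ in the third color would yield a realization of $F$. So there is a \emph{good} choice $(J,\eps,A_1,\dots,A_L)$, meaning one with $|J|=p$, all $\Lambda_j(A_j)>\beta$, and $|d_{ij}(A_i,A_j)-\eps|<\eta/2$ for $i<j$ in $J$.

There are finitely many choices, and each is good on an open set of tuples $\Lambda$. A partition of unity therefore gives a random good choice whose distribution is continuous in $\Lambda$. Let $\rho_j$ be the distribution of its set $A_j$.

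Fix $\Lambda$ and apply the regularity lemma again, with $\zeta'=\eta\beta^2/100$. For any sets $A,B$, the quantity $\Lambda_i(A)\Lambda_j(B)d_{ij}(A,B)$ is determined up to $2\zeta'$ by the measures of the intersections of $A$ and $B$ with the parts. Classify the good choices by $J$, $\eps$, and these intersection measures for all the $A_j$, rounded to multiples of $\zeta'/R(\zeta',L)$. The number $R'$ of classes is bounded in terms of $F,p,\eta$. Replacing $A_j$ by its counterpart from another choice in the same class changes $d_{ij}(A_i,A_j)$ by less than $\eta/2$.

Take $J$ and $\eps$ from the most likely class. With probability at least $(R')^{-p}$, the $p$ independent choices that produce the sets $W_j$, $j\in J$, all lie in this class. So $\gamma=\min(\beta,(R')^{-p})$ works.
\end{proof}

\subsection{An unpredictable element}

We next extract what we need from a failure of Theorem~\ref{thm:cell}. Write $U_{<j}=U_1\cup\dots\cup U_{j-1}$.

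\begin{lem}\label{lem:w}
For all positive integers $L,D,p$ and all $\beta>0$, there is an $s$ with the following property. Let $m\ge2$ and $|V|=N$. Suppose that every cell $Y$ has a subset $U(Y)$ of size at most $m$ such that each $U(Y)$-cell contains at most $N/m^s$ elements of $Y$. Then there are $w\in V$ and $U_1,\dots,U_L\subseteq V$, and for each $j\in[L]$ and $Z\subseteq U_{<j}$ with $|Z|\le D$ there is a probability measure $\lambda_{j,Z}$ on a set $X_{j,Z}\subseteq U_j$, such that the following hold.
\begin{enumerate}
\item[(a)] We have $c(z,x)=c(z,w)$ for all $z\in Z$ and $x\in X_{j,Z}$.
\item[(b)] Let $A$ be an intersection of at most $p$ sets of the forms
\[
\{x:c(z,x)=\eps\}\qquad\text{and}\qquad\big\{x:\mu\{y:c(x,y)\ne\eps\}\le1/(4p)\big\},
\]
where $\eps\in\{0,1\}$, $z\in U_{<j}$, and $\mu$ is some $\lambda_{j',Z'}$ with $j'>j$, conditioned on a set of positive measure. If $\lambda_{j,Z}(A)\ge\beta$, then $c(\cdot,w)$ takes both values on $A\cap X_{j,Z}$.
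\end{enumerate}
\end{lem}

\begin{proof}
For $j=1,\dots,L$, let $\mathcal Y_j$ consist of all $Z$-cells with $Z\subseteq U_{<j}$ and $|Z|\le D$, and put $U_j=\bigcup_{Y\in\mathcal Y_j}U(Y)$. Then $\sum_j(|\mathcal Y_j|+|U_j|)\le M$ for some $M\ge m$ with $M=m^{O_{L,D}(1)}$. Let $C$ be a large integer depending on $L,p,\beta$. Put $h_{L+1}=0$ and $h_j=C(h_{j+1}+\lceil\log M\rceil)$. Since $h_1=O(\log m)$, we can choose $s$ independently of $m$ so that $m^s\ge4M2^{h_1}$. Call a cell \emph{large} if it has at least $N/(4M)$ elements.

Let $Y\in\mathcal Y_j$ be large, with $U(Y)=\{u_1,\dots,u_k\}$. For $w\in Y$, let $Y_i$ be the intersection of $Y$ with the $\{u_1,\dots,u_i\}$-cell of $w$, and define
\[
t_i=\min\big(h_j,\log(|Y|/|Y_i|)\big),\qquad \nu_{j,Y,w}(u_i)=(t_i-t_{i-1})/h_j.
\]
This is a probability measure, since $t_0=0$ and $t_k=h_j$. It is determined by the last $i$ with $t_i<h_j$ together with $Y_i$. So at most $m2^{h_j}$ measures arise as $w$ varies.

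Fix $A\subseteq V$ and $\eps\in\{0,1\}$. Call $w\in Y$ \emph{exceptional} for $(j,Y,A,\eps)$ if $\nu_{j,Y,w}(A)\ge\beta/2$ and $c(\cdot,w)$ equals $\eps$ throughout $A\cap U(Y)$. We claim that at most $2^{-\beta h_j/2}|Y|$ elements are exceptional. Starting from $Y$, split the current set by $c(u_i,\cdot)$ for $i=1,\dots,k$. If $u_i\in A$, keep the part with value $\eps$, stopping if it is empty. Otherwise keep a random part, with probability proportional to its size. The final set $Y_k$ of an exceptional element is reached with probability
\[
\frac{|Y_k|}{|Y|}\prod_{u_i\in A}\frac{|Y_{i-1}|}{|Y_i|}\ge2^{\beta h_j/2}\,\frac{|Y_k|}{|Y|}.
\]
Summing over these final sets proves the claim.

For $j=L,\dots,1$ in turn, we replace each distinct measure $\nu=\nu_{j,Y,w}$ by a measure $\hat\nu$ supported on at most $h_j$ of its atoms. Let $\mathcal A_j$ be the family of intersections described in (b), but with $\mu$ ranging over all conditionings of all measures $\hat\nu$ from levels $j'>j$. There are at most $Mm4^{h_{j+1}}$ such $\mu$, so
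\[
|\mathcal A_j|\le(5M^24^{h_{j+1}})^p\le2^{5ph_j/C}.
\]
Let $\hat\nu$ be the empirical measure of $h_j$ samples from $\nu$. Since $|\mathcal A_j|e^{-\beta^2h_j/2}<1$, Hoeffding's inequality lets us choose the samples so that $\hat\nu(A)\le\nu(A)+\beta/2$ for every $A\in\mathcal A_j$.

Now choose $w\in V$ uniformly. It lies in a member of $\bigcup_j\mathcal Y_j$ that is not large with probability at most $1/4$. It is exceptional for some $(j,Y,A,\eps)$ with $A\in\mathcal A_j$ with probability at most $\sum_j2M|\mathcal A_j|2^{-\beta h_j/2}\le1/4$. Fix a $w$ for which neither happens. Given $j$ and $Z$, let $Y$ be the $Z$-cell of $w$, and set $X_{j,Z}=U(Y)$ and $\lambda_{j,Z}=\hat\nu_{j,Y,w}$. Both (a) and (b) follow.
\end{proof}

\subsection{The fixed point}

\begin{proof}[Proof of Theorem~\ref{thm:cell}]
Let $P'$ be the poset given by Lemma~\ref{lem:ramsey} for two remote elements. Put $K=|P'|$, let $P$ be the poset given by that lemma for $K$ remote elements, and put $p=|P|$. Take $L$ and $\gamma$ from Lemma~\ref{lem:reg} with $\eta=1/(64p^4)$. Define
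\[
\delta=2^{-p-1-LK}\gamma^{p+1},\qquad t=\lceil(2K/\delta)^2\rceil,\qquad n_1=1,\qquad n_j=t(n_1+\dots+n_{j-1}).
\]
Take $s$ from Lemma~\ref{lem:w} with $D=2^{n_L}$ and $\beta=\gamma/(8p)$. Suppose that the theorem fails for this $s$, and fix the objects provided by that lemma.

A \emph{rule} $\kappa$ assigns a probability distribution $\kappa_{j,Z}$ on $X_{j,Z}$ to each pair $(j,Z)$. The rules form a finite product of simplices. Each rule determines two random processes.

\medskip\noindent\textbf{The first process.}
For $j=1,\dots,L$ and each $S\subseteq\mathbb N$ of size $n_j$, put
\[
Z_S=\big\{y_{S'}:S'\subseteq S,\ |S'|\in\{n_1,\dots,n_{j-1}\}\big\}.
\]
Sample $y_S$ from $\kappa_{j,Z_S}$, as a fixed function of $j$, $Z_S$, and an independent uniform variable $\xi_S\in[0,1]$. Thus $y_S$ depends only on the $\xi_{S'}$ with $S'\subseteq S$, and does so symmetrically under permutations of $S$. Let $\mathcal L_j$ and $\pi_j$ be the distributions of $Z_S$ and $y_S$, and let $\Lambda_j=\E\lambda_{j,Z_S}$. Let $\rho_1,\dots,\rho_L$ be assigned to $\Lambda$ by Lemma~\ref{lem:reg}. All these distributions are continuous in $\kappa$.

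\medskip\noindent\textbf{The second process.}
This process has parameters $J=\{j_1<\dots<j_p\}\subseteq[L]$ and $\eps\in\{0,1\}$. Sample $Z_v\sim\mathcal L_{j_v}$ and $W_v\sim\rho_{j_v}$ for $v\in P$, all independently. Put $\lambda_v=\lambda_{j_v,Z_v}$ and $\mu_v=\lambda_v(\cdot\mid W_v)$, with $\mu_v=\lambda_v$ if $\lambda_v(W_v)=0$. For $v=1,\dots,p$, let $x_v$ be the first element of $X_{j_v,Z_v}$, in a fixed ordering of $V$, such that
\begin{enumerate}
\item[(i)] $c(x_u,x_v)=\eps$ for all $u<_Pv$;
\item[(ii)] $\mu_{v'}\{y:c(x_v,y)\ne\eps\}\le1/(4p)$ for all $v'>_Pv$;
\item[(iii)] $c(x_v,w)=1-\eps$.
\end{enumerate}
If there is no such element, let $x_v$ be the first element of $X_{j_v,Z_v}$. By induction, $x_v$ is a function of the pairs $(Z_u,W_u)$ for which $u$ touches $v$. So the variables indexed by pairwise remote elements are mutually independent.

\medskip\noindent\textbf{Matching the distributions.}
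Define a new rule $\kappa'$ as follows. Given $(j,Z)$, choose $(J,\eps)$ uniformly subject to $j\in J$, say $j=j_v$. Run the second process with $Z_v$ set equal to $Z$, and let $\kappa'_{j,Z}$ be the distribution of $x_v$. The map $\kappa\mapsto\kappa'$ is continuous, so by Brouwer's theorem we may fix a rule with $\kappa'=\kappa$. Averaging over $Z\sim\mathcal L_j$ shows that $\pi_j$ is the average, over at most $2^L$ pairs $(J,\eps)$, of the distribution of the corresponding $x_v$. Hence, for every choice of parameters,
\begin{equation}\label{eq:dom}
\Pr[x_v=x]\le2^L\pi_{j_v}(x)\qquad\text{for all }v\in P,\ x\in V.
\end{equation}

\medskip\noindent\textbf{Analyzing the second process.}
Use the parameters $J,\eps$ given by Lemma~\ref{lem:reg}, and condition on sets $W_v$ satisfying \eqref{eq:pure}. The variables $g_v=\lambda_v(W_v)/\Lambda_{j_v}(W_v)$ are independent, have mean $1$, and are at most $1/\gamma$. Reweight the probability measure by $\prod_vg_v$. The $Z_v$ remain independent, and the mean of $\mu_v$ becomes $\Lambda_{j_v}(\cdot\mid W_v)$.

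Under the new measure, $g_v<1/(4p)$ has probability at most $1/(4p)$. Also, $(\mu_u\times\mu_v)\{c\ne\eps\}$ has mean at most $\eta$ for $u<v$. So by Markov's inequality, with new probability at least $1/2$,
\begin{equation}\label{eq:success}
\lambda_v(W_v)\ge\frac{\gamma}{4p}\quad\text{for all }v,\qquad(\mu_u\times\mu_v)\{c\ne\eps\}\le\frac1{(4p)^2}\quad\text{for all }u<v.
\end{equation}
Undoing the reweighting and the conditioning, \eqref{eq:success} has probability at least $\gamma^{p+1}/2$.

On this event every $x_v$ satisfies (i)--(iii), by induction on $v$. Indeed, each condition in (i) excludes $\mu_v$-measure at most $1/(4p)$, by (ii) for $x_u$. Each condition in (ii) does the same, by \eqref{eq:success} and Markov's inequality. So the set defined by (i) and (ii) has $\mu_v$-measure at least $3/4$, and hence $\lambda_v$-measure at least $\beta$. By Lemma~\ref{lem:w}(b), it contains an element of $X_{j_v,Z_v}$ satisfying (iii).

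Lemma~\ref{lem:ramsey} now gives a set $I$ of $K$ pairwise remote elements on which all pairs have color $\eps$. Some fixed $I$ arises in this way with probability at least $2^{-p-1}\gamma^{p+1}$. Let $i_1<\dots<i_K$ be the indices $j_v$ with $v\in I$. By independence and \eqref{eq:dom}, independent samples $z_v\sim\pi_{i_v}$, $v\in[K]$, satisfy
\begin{equation}\label{eq:clique}
\Pr\big[c(z_v,w)=1-\eps\text{ for all }v,\text{ and }c(z_u,z_v)=\eps\text{ for all }u<v\big]\ge\delta.
\end{equation}

\medskip\noindent\textbf{Analyzing the first process.}
For $v\in P'=[K]$ in turn, let $R_v=\bigcup_{u<_{P'}v}S_u$, and obtain a set $S_v$ of size $n_{i_v}$ by adding unused integers to $R_v$. Then $|R_v|\le|S_v|/t$, and remote elements receive disjoint sets. Call a sequence $(a_v)_{v\in P'}$ \emph{suitable} if $c(a_v,w)=1-\eps$ for all $v$, and $c(a_u,a_v)=\eps$ for all remote $u<v$. Take the $z_v$ to be independent of the first process, and let $q_v$ be the probability that
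\[
(y_{S_1},\dots,y_{S_v},z_{v+1},\dots,z_K)
\]
is suitable. By \eqref{eq:clique}, $q_0\ge\delta$. We claim that $|q_v-q_{v-1}|\le t^{-1/2}$.

For a fixed $A\subseteq V$, let $\phi_A=\Pr[y_{S_v}\in A\mid(\xi_S)_{S\subseteq R_v}]$, which has mean $\pi_{i_v}(A)$. There are $t$ disjoint subsets of $S_v$ of size $|R_v|$. The conditional probabilities defined by these subsets are independent, and by symmetry they have equal variances. Bessel's inequality therefore gives $\operatorname{Var}\phi_A\le1/t$.

Now condition on $z_{v+1},\dots,z_K$ and on all $\xi_S$ with $S\subseteq S_1\cup\dots\cup S_{v-1}$. This decides the requirements not involving the $v$th entry. The remaining requirements say that this entry lies in a certain set $A$. Their conditional probability is $\pi_{i_v}(A)$ if the entry is $z_v$, and $\phi_A$ if it is $y_{S_v}$. The set $A$ depends only on $z_{v+1},\dots,z_K$ and on the $y_{S_u}$ with $u$ remote from $v$, so it is independent of $(\xi_S)_{S\subseteq S_v}$. Hence $|q_v-q_{v-1}|\le\E|\phi_A-\pi_{i_v}(A)|\le t^{-1/2}$, as claimed.

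It follows that $q_K\ge\delta/2>0$, so $(y_{S_v})_{v\in P'}$ is suitable in some outcome. If $u<_{P'}v$, then $y_{S_u}\in Z_{S_v}$, and Lemma~\ref{lem:w}(a) gives $c(y_{S_u},y_{S_v})=c(y_{S_u},w)=1-\eps$. By the choice of $P'$, some remote pair also has color $1-\eps$. This contradicts suitability.
\end{proof}

\section{Upper bounds on oriented Ramsey numbers}\label{sec:upper}

We view a tournament as the relation with $c(x,y)=1$ exactly when $x\to y$. Throughout Sections~\ref{sub:block} and~\ref{sub:twins}, $F$ is a fixed ordered poset, and constants may depend on it. We first turn Theorem~\ref{thm:cell} into approximate blowups of polynomial size. We then use these to build an arbitrary tournament one vertex at a time, which gives Theorem~\ref{thm:EH}. Section~\ref{sub:finish} deduces Theorem~\ref{thm:upper}.

\subsection{Blockades}\label{sub:block}

\begin{defn}
Let $T_0,\dots,T_M$ be tournaments on a common vertex set $\Omega$. An \emph{$n$-blockade} consists of disjoint nonempty \emph{blocks} $B_1,\dots,B_n\subseteq\Omega$ of equal size and \emph{pattern} tournaments $\widetilde T_0,\dots,\widetilde T_M$ on $[n]$, with the following property. For all $j$, all $i\ne i'$, and all $x\in B_i$, at most $n^{-3}|B_{i'}|$ edges of $T_j$ between $x$ and $B_{i'}$ disagree with the direction of $ii'$ in $\widetilde T_j$.
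\end{defn}

\begin{lem}\label{lem:block}
For every $M$ there is a $b$ such that, if $T_0,\dots,T_M$ avoid $F$, $n\ge2$, and $|\Omega|\ge n^b$, then there is an $n$-blockade with blocks of size at least $|\Omega|/n^b$.
\end{lem}

\begin{proof}
Let $c_j$ be the relation of $T_j$, and define $c((x,j),(y,j'))=c_j(x,y)$ on $\Omega\times\{0,\dots,M\}$. Let $F^*$ be the ordered poset on $F^{M+1}$ in which tuples are compared, in both orders, at their first differing coordinate. Every $(M+1)$-coloring of $F^*$ has a monochromatic copy of $F$. Indeed, either one color meets every fiber of the first coordinate, or some fiber omits that color and induction applies. So $c$ avoids $F^*$. Let $s$ be given by Theorem~\ref{thm:cell} for $F^*$.

Put $\zeta=n^{-a}$ and $m=\zeta^{-3}$, where the integer $a$ is large in terms of $s$ and $M$. Let $b=a(3s+1)$, so that $n^b=m^s/\zeta$. Cells of $c$ have the form $Y\times\{0,\dots,M\}$. So there is a set $Y\subseteq\Omega$ with the following property. Whenever $Y$ is partitioned by at most $m$ out-neighborhoods $N^+_{T_j}(x)$ with $x\in Y$, some part is \emph{large}, meaning that its size exceeds $|\Omega|/m^s\ge1/\zeta$.

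Say that a set \emph{splits} $C$ if it contains between $\zeta|C|$ and $(1-\zeta)|C|$ elements of $C$. Start with the trivial partition of $Y$, and give each large part $C$ weight $|C|^2$. While one of these out-neighborhoods splits parts carrying at least a $\zeta$ fraction of the weight, refine the partition by it. Each step multiplies the total weight by at most $1-\zeta^2$. Since $(1-\zeta^2)^m<m^{-2s}$, the procedure stops in fewer than $m$ steps. Sampling by weight then gives a random large part that each out-neighborhood splits with probability less than $\zeta$.

Let $C,C'$ be independent such parts, and choose $x,x'\in C$ and $y,y'\in C'$ uniformly and independently. Each of the events $c_j(x,y)\ne c_j(x,y')$ and $c_j(y',x)\ne c_j(y',x')$ has probability at most $3\zeta$. Also $\Pr[y'\in\{x,x'\}]\le2\zeta$. Hence $\Pr[c_j(x,y)\ne c_j(x',y')]\le8\zeta$. If $d_j$ is the mean of $c_j$ on $C\times C'$, this gives $\E\min(d_j,1-d_j)\le8\zeta$.

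So there are large parts $C_1,\dots,C_n$ with $\min(d_j,1-d_j)\le8(M+1)n^2\zeta$ for all $j$ and all pairs. They are distinct, and hence disjoint, because a part paired with itself has $1/4\le d_j\le1/2$. Define the patterns by majority. Pass to random subsets of size $\lceil|\Omega|/m^s\rceil$, chosen so that all densities of disagreeing edges are at most $8(M+1)^2n^4\zeta$. Delete each vertex for which, in some $T_j$, more than a $1/(2n^3)$ fraction of its edges to some other subset disagree with the pattern. This deletes at most a $16(M+1)^3n^8\zeta\le1/2$ fraction of each subset. Trimming to a common size, at least half the original, gives the blockade.
\end{proof}

A vertex is \emph{mixed} on a set if, in $T_0$, it has both an in-neighbor and an out-neighbor there. The next proof adapts the iterative sparsification argument of Nguyen, Scott, and Seymour \cite[Section 3]{NSS} to tournaments.

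\begin{lem}\label{lem:mixed}
For all integers $M\ge0$ and $a\ge2$ there is a $g$ with the following property. Suppose that $T_0,\dots,T_M$ avoid $F$ and $\alpha(T_0)<|\Omega|^{1/g}$. Then for some $k\ge36$ there are a $k^a$-blockade with $\alpha(\widetilde T_0)<2k^2$ and a vertex that is mixed on at least $k^{a-1}$ of its blocks.
\end{lem}

\begin{proof}
Take $b$ from Lemma~\ref{lem:block}, let $C=\max(ab+1,72b)$, and let $g$ be large in terms of $C$. By shrinking $\Omega$, assume that $\alpha(T_0[A])\ge|A|^{1/g}$ for every proper subset $A$. Write $N=|\Omega|$. Since $N^{1/g}>\alpha(T_0)\ge2$, we have $N>2^g$, and so $N^{1/g}>\log N>g$.

Call $S\subseteq\Omega$ \emph{$k$-transitive} if $T_0[S]$ has an ordering in which every vertex meets at most $|S|/k$ backward edges. In any blockade, the union of $2k$ blocks that are transitive in $\widetilde T_0$ is $k$-transitive. So Lemma~\ref{lem:block} with $n=2^{72}$ gives a $36$-transitive set of size at least $N/36^C$.

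Let $k$ be the largest integer in $[36,4N^{2/g}]$ for which there is a $k$-transitive set $S$ with $|S|\ge N/k^C$, and fix such an ordering of $S$. As $g$ is large, $|S|\ge2k^{ab}$. Greedy selection gives a transitive subset of size at least $|S|/(|S|/k+1)\ge k/2$, so $k^2\le4N^{2/g}$. By maximality, there is no $k^2$-transitive set of size at least $N/k^{2C}$. Hence every $k^a$-blockade with blocks of size at least $|S|/(2k^{ab})$ has $\alpha(\widetilde T_0)<2k^2$.

Suppose that the lemma fails. By Lemma~\ref{lem:block} and averaging, every subset of $S$ of size at least $|S|/2$ then contains a set $B$ with $|S|/(2k^{ab})\le|B|\le|S|/k$ on which at most $|S|/k$ vertices of $S$ are mixed.

For $i=1,\dots,\lceil k/6\rceil$, choose such a set $B$ among the undeleted vertices of $S$. The previously chosen vertices $v_1,\dots,v_{i-1}$ divide the ordering into at most $k$ intervals. Let $A_i$ be the largest intersection of $B$ with one of them, and choose $v_i\in A_i$. Delete $B$, all vertices mixed on $B$, and all vertices joined to $v_i$ by a backward edge. Each step deletes at most $3|S|/k$ vertices, so all the steps can be carried out.

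Let $i<i'$. Every vertex of $A_{i'}$ lies on the same side of $v_i$ as $v_{i'}$, is joined to $v_i$ by a forward edge, and is not mixed on $A_i$. So all edges between $A_i$ and $A_{i'}$ follow the order of $v_i$ and $v_{i'}$. Therefore
\[
\alpha(T_0)\ge\sum_i|A_i|^{1/g}\ge\frac k6\left(\frac{N}{k^{C+ab+2}}\right)^{1/g}\ge N^{1/g},
\]
where we used $k/6\ge\sqrt k$. This is a contradiction.
\end{proof}

\subsection{Systems of twins}\label{sub:twins}

We would like to use the mixed vertex to extend a subtournament of the pattern. The difficulty is that its neighbors may be atypical in their blocks, so the edges between them need not follow the pattern. We therefore apply Lemma~\ref{lem:mixed} many times. If the edges change often enough, the changes themselves produce any tournament we want.

\begin{defn}
An \emph{$M$-system} in a tournament $T$ consists of tournaments $T_0,\dots,T_M$ on a set $\Omega$, together with distinct vertices $u_1,\dots,u_M$ and $x(\omega,S)$ of $T$, for $\omega\in\Omega$ and $S\subseteq[M]$, such that the following hold.
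\begin{enumerate}
\item For $\omega\ne\omega'$, the edge between $x(\omega,S)$ and $x(\omega',S')$ is directed as $\omega\omega'$ is in $T_0$ if $S\cap S'=\varnothing$, and as in $T_j$ if $S\cap S'=\{j\}$.
\item For each $j\in[M]$, either $x(\omega,\varnothing)\to u_j\to x(\omega,\{j\})$ for all $\omega$, or $x(\omega,\{j\})\to u_j\to x(\omega,\varnothing)$ for all $\omega$.
\end{enumerate}
\end{defn}

Each $T_j$ is isomorphic to a subtournament of $T$, so it avoids $F$ if $T$ does.

\begin{lem}\label{lem:system}
For all $M$ and $g$ there is a $g'$ such that every tournament $T$ that avoids $F$ and has $\alpha(T)<|T|^{1/g'}$ contains an $M$-system with $\alpha(T_0)<|\Omega|^{1/g}$.
\end{lem}

\begin{proof}
The case $M=0$ is trivial. To pass from $M$ to $M+1$, take an integer $a\ge3g+M+2$. By induction, $T$ has an $M$-system to which Lemma~\ref{lem:mixed} applies with this $a$. Let $u$ be the resulting vertex and $n=k^a$. Keep the blocks $B_i$ that do not contain $u$ and on which $u$ is mixed. In each, fix an in-neighbor and an out-neighbor of $u$, and choose a uniformly random vertex $\omega_i$.

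Since $3(M+1)n^2\cdot n^{-3}<1$, we can choose the $\omega_i$ so that, in every $T_j$, all edges joining an $\omega_i$ to one of the three chosen vertices of another block follow the pattern. Keep a set $\Omega'$ of at least $(k^{a-1}-1)/2\ge k^{a-2}$ indices such that the $\omega_i$ are all in-neighbors or all out-neighbors of $u$. Let $\omega_i'$ be the fixed neighbor of the opposite kind.

For $i\in\Omega'$ and $S\subseteq[M]$, put
\[
x'(i,S)=x(\omega_i,S),\qquad x'(i,S\cup\{M+1\})=x(\omega'_i,S),\qquad u_{M+1}=x(u,\varnothing).
\]
Let $T'_j=\widetilde T_j[\Omega']$ for $j\le M$, and direct $ii'$ in $T'_{M+1}$ as $\omega'_i\omega'_{i'}$ is directed in $T_0$. This is an $(M+1)$-system. Indeed, unless both index sets contain $M+1$, one of the two vertices involved is an $\omega_i$, so the relevant edge follows the pattern. Finally, $\alpha(T'_0)<2k^2\le|\Omega'|^{1/g}$.
\end{proof}

\begin{lem}\label{lem:all}
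For every tournament $Q$ there is a $g$ such that every tournament $T$ that avoids $F$ and has $\alpha(T)<|T|^{1/g}$ contains $Q$.
\end{lem}

\begin{proof}
We use induction on $q=|Q|$, the case $q=1$ being trivial. Let $g_0\ge1$ work for $Q-v$, where $v$ is any vertex. By Lemma~\ref{lem:system}, if $g$ is large, then $T$ has an $M$-system with $M=q^4$ and $|\Omega|>\alpha(T_0)^{2qg_0}$. Call a pair in $\Omega$ \emph{flexible} if its directions in $T_j$ and $T_0$ differ for at least $q^2$ values of $j$.

Suppose that some $q$ elements are pairwise flexible, and identify them with $V(Q)$. To the pairs $e$ on which $T_0$ and $Q$ differ, assign distinct indices $j(e)$ such that $T_{j(e)}$ and $T_0$ differ on $e$. Let $S_\omega$ be the set of indices assigned to pairs containing $\omega$. Then the vertices $x(\omega,S_\omega)$ form a copy of $Q$.

Otherwise, the Erd\H os--Szekeres bound for Ramsey numbers gives a set $\Omega'$ with no flexible pair and $(|\Omega'|+1)^q>|\Omega|$. Then $|\Omega'|>\alpha(T_0)^{g_0}$, so $T_0[\Omega']$ contains a copy of $Q-v$. Since $\binom q2q^2<M$, some $T_j$ with $j\in[M]$ agrees with $T_0$ on this whole copy. We may therefore represent each of its vertices $\omega$ by either $x(\omega,\varnothing)$ or $x(\omega,\{j\})$. Making these choices according to the edges at $v$, and adding $u_j$, gives a copy of $Q$.
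\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:EH}]
Let $P^{\mathrm{op}}$ be $P$ with both orders reversed. Let $F_0$ consist of $P$ followed by $P^{\mathrm{op}}$, with no comparabilities between them. Obtain $F$ by appending, for each $u\in F_0$, a new element that lies above exactly the elements $\le_{F_0}u$. For $u<v$ in $F_0$, this element is above $u$ but not above $v$. So every realization of $F$ is injective on $F_0$. An injective realization of $P$ in color $0$, or of $P^{\mathrm{op}}$ in color $1$, is a copy of $T_P$. Thus every $T_P$-free tournament avoids $F$, and we apply Lemma~\ref{lem:all} with $Q=T_P$.
\end{proof}

\subsection{Completing the proof}\label{sub:finish}

The following lemma explains why posets are relevant to acyclic digraphs.

\begin{lem}\label{lem:hom}
For every $\Delta$ there is an ordered poset $P$ such that every acyclic digraph $H$ of maximum degree at most $\Delta$ has a homomorphism to $T_P$.
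\end{lem}

\begin{proof}
Let $K=(\Delta+1)^{\Delta+2}$. The elements of $P$ are the pairs $(i,S)$ with $i\in[\Delta+1]$ and $S\subseteq[K]$. Put $(i,S)<_P(i',S')$ if $i<i'$ and $S\subseteq S'$, and take any linear order that sorts by the first coordinate.

Choose a proper coloring $\chi:V(H)\to[\Delta+1]$. Also choose greedily a labeling $\ell:V(H)\to[K]$ that gives different labels to vertices within distance $\Delta+1$ in the underlying graph. Let $A(v)$ be the set of vertices reachable from $v$, including $v$, by directed paths along which $\chi$ decreases. Such paths have at most $\Delta$ edges. Define $\psi(v)=(\chi(v),\ell(A(v)))$.

Let $u\to v$ be an edge. If $\chi(u)>\chi(v)$, then $A(v)\subseteq A(u)$, so $\psi(v)<_P\psi(u)$. If $\chi(u)<\chi(v)$, then $u\notin A(v)$, so $\ell(u)\notin\ell(A(v))$. In this case $\psi(u)$ precedes $\psi(v)$ and is incomparable with it. In both cases $\psi(u)\to\psi(v)$ in $T_P$, provided that $u\notin A(v)$ in the second case; and this holds because $H$ is acyclic.
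\end{proof}

We finish with dependent random choice for hypergraphs, following Kostochka and R\"odl \cite{KR} and Conlon, Fox, and Sudakov \cite{CFS}.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Assume that $n\ge2$. Take $P$ and $\psi:H\to T_P$ from Lemma~\ref{lem:hom}, let $q=|P|$, and take an integer $g$ from Theorem~\ref{thm:EH}. Put $t=2q\Delta$, $\delta_q=n^{-gq}$, and $\delta_{j-1}=\delta_j^t/2$. Choose an integer $C\ge gq$, depending only on $\Delta$, so that $N=n^C$ satisfies $N\ge n^2$ and $\delta_1N\ge n$.

Let $T$ be a tournament on a set $V$ of size $N$. If $\alpha(T)\ge n$, then $T$ contains $H$. Otherwise every set of $n^g$ vertices contains $T_P$. By double counting, the set $E_q\subseteq V^q$ of labeled copies of $T_P$ has size at least $\binom Nq/\binom{n^g}q\ge\delta_qN^q$.

For $j=q,\dots,2$, we find $E_{j-1}\subseteq V^{j-1}$ of size at least $\delta_{j-1}N^{j-1}$ such that any $\Delta$ of its members, not necessarily distinct, have at least $n$ common extensions. Here an extension of a tuple is a vertex that can be appended to it to give a member of $E_j$. Choose $t$ vertices independently at random, and keep the tuples that all of them extend. By convexity, at least $\delta_j^tN^{j-1}$ tuples are kept in expectation. The expected number of lists of $\Delta$ kept tuples with fewer than $n$ common extensions is at most $N^{q\Delta}(n/N)^t\le1$. Deleting one tuple from each such list gives $E_{j-1}$ in some outcome. At the end, $|E_1|\ge n$.

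We embed $H$ in $q$ rounds, maintaining for each edge a tuple that lies in $E_j$ after round $j$. Initially all tuples are empty. In round $j$, map each vertex $v$ with $\psi(v)=j$ to an unused common extension of the at most $\Delta$ tuples belonging to its edges, and append this image to those tuples. No edge has both ends treated in the same round. Extend all other tuples arbitrarily within $E_j$. Finally, the tuple of an edge $u\to v$ is a copy of $T_P$ with the images of $u$ and $v$ in positions $\psi(u)$ and $\psi(v)$. So every edge is preserved.
\end{proof}

\section{Concluding remarks}\label{sec:conc}

Let $e(\Delta)=\limsup_{n\to\infty}\log f_\Delta(n)/\log n$. We have shown that $c\Delta\le e(\Delta)<\infty$, but we have not determined the growth of $e(\Delta)$. Our upper bound uses the Graham--Rothschild theorem and the regularity lemma, and is enormous.

\begin{problem}
Is $e(\Delta)=O(\Delta)$?
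\end{problem}

Any upper bound on $e(\Delta)$ implies a statement of Erd\H os--Hajnal type. Indeed, if some acyclic digraph of maximum degree $D\ge2$ has no homomorphism to a tournament $R$, then Lemma~\ref{lem:ladder} gives $|R|\le\alpha(R)^{e(3D+2)}$. So a negative answer would follow from finding such tournaments with $\log|R|/\log\alpha(R)$ superlinear in $D$.

\begin{thebibliography}{99}\small
\bibitem{APS} N. Alon, J. Pach, and J. Solymosi, Ramsey-type theorems with forbidden subgraphs, \emph{Combinatorica} 21 (2001), 155--170.
\bibitem{BMSW1} D. Brada\v c, P. Morawski, B. Sudakov, and Y. Wigderson, Ordered Ramsey numbers of graphs with $m$ edges, arXiv:2412.17599.
\bibitem{BMSW2} D. Brada\v c, P. Morawski, B. Sudakov, and Y. Wigderson, Ramsey numbers of digraphs with local edge structure, arXiv:2509.05055.
\bibitem{BLS} M. Buci\'c, S. Letzter, and B. Sudakov, Directed Ramsey number for trees, \emph{J. Combin. Theory Ser. B} 137 (2019), 145--177.
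\bibitem{Ch} K. Choromanski, Upper bounds for Erd\H os--Hajnal coefficients of tournaments, \emph{J. Graph Theory} 74 (2013), 122--132.
\bibitem{CRST} V. Chv\'atal, V. R\"odl, E. Szemer\'edi, and W. T. Trotter, The Ramsey number of a graph with bounded maximum degree, \emph{J. Combin. Theory Ser. B} 34 (1983), 239--243.
\bibitem{CFLS} D. Conlon, J. Fox, C. Lee, and B. Sudakov, Ordered Ramsey numbers, \emph{J. Combin. Theory Ser. B} 122 (2017), 353--383.
\bibitem{CFS} D. Conlon, J. Fox, and B. Sudakov, Ramsey numbers of sparse hypergraphs, \emph{Random Structures Algorithms} 35 (2009), 1--14.
\bibitem{EH} P. Erd\H os and A. Hajnal, Ramsey-type theorems, \emph{Discrete Appl. Math.} 25 (1989), 37--52.
\bibitem{EM} P. Erd\H os and L. Moser, On the representation of directed graphs as unions of orderings, \emph{Publ. Math. Inst. Hungar. Acad. Sci.} 9 (1964), 125--132.
\bibitem{FHW} J. Fox, X. He, and Y. Wigderson, Ramsey numbers of sparse digraphs, \emph{Israel J. Math.} 263 (2024), 1--48.
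\bibitem{GR} R. L. Graham and B. L. Rothschild, Ramsey's theorem for $n$-parameter sets, \emph{Trans. Amer. Math. Soc.} 159 (1971), 257--292.
\bibitem{GMR} V. Guruswami, R. Manokaran, and P. Raghavendra, Beating the random ordering is hard: inapproximability of maximum acyclic subgraph, \emph{Proc. FOCS} (2008), 573--582.
\bibitem{KR} A. V. Kostochka and V. R\"odl, On Ramsey numbers of uniform hypergraphs with given maximum degree, \emph{J. Combin. Theory Ser. A} 113 (2006), 1555--1564.
\bibitem{KMO} D. K\"uhn, R. Mycroft, and D. Osthus, A proof of Sumner's universal tournament conjecture for large tournaments, \emph{Proc. Lond. Math. Soc.} 102 (2011), 731--766.
\bibitem{Li} X. Li, Multicolor Ramsey numbers of ordered matchings, arXiv:2609.08157.
\bibitem{Ma} D. Ma\v sulovi\'c, Pre-adjunctions and the Ramsey property, \emph{European J. Combin.} 70 (2018), 268--283.
\bibitem{MW} P. Morawski and Y. Wigderson, Oriented Ramsey numbers of graded digraphs, arXiv:2405.01069.
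\bibitem{NSS} T. Nguyen, A. Scott, and P. Seymour, Induced subgraph density. VI. Bounded VC-dimension, arXiv:2312.15572.
\bibitem{St} R. Stearns, The voting problem, \emph{Amer. Math. Monthly} 66 (1959), 761--763.
\bibitem{Tao} T. Tao, Szemer\'edi's regularity lemma revisited, \emph{Contrib. Discrete Math.} 1 (2006), 8--28.
\end{thebibliography}
\end{document}
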